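\documentclass[12pt,letterpaper]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\operatorname{Im}}
\newcommand{\ep}{\epsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Partial regularity for 3d cubic NLS]
{Partial regularity for the 3d cubic nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the singularities of $H^1$ solutions to the focusing 3d cubic
nonlinear Schr\"odinger equation (NLS) $i\partial_tu+\Delta u+|u|^2u=0$,
with no assumption of symmetry, decay or size, and prove an analogue of
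the Caffarelli-Kohn-Nirenberg theorem. A point is regular, in the sense
of the scale-invariant norms, if $r^{-1}\iint|\nabla u|^2$ is below an
absolute constant on the small parabolic cylinders of radius $r$ around
it. Consequently, if $u$ blows up at time $T$ and
$\int_0^T\|\nabla u\|_{L^2}^2\,dt<\infty$, then $u(t)$ converges in $L^2$
and the singular set is nonempty, compact and of zero length. At the
self-similar rate it is finite. The known solutions that blow up on a
circle show that the integrability condition is essentially sharp. For
faster rates, including that of the contracting sphere, we construct the
limiting profile and bound the dimension of the set where mass is lost.
Finally, every initial datum either blows up together with all nearby
data or has a global, partially regular weak solution. The second
alternative applies on the whole boundary of the scattering set.
\end{abstract}

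\maketitle

\section{Introduction}

This paper concerns the focusing cubic nonlinear Schr\"odinger equation
(NLS)
\begin{equation}\label{E:NLS}
i\partial_tu+\Delta u+|u|^2u=0,\qquad (x,t)\in\R^3\times\R .
\end{equation}
Each $u_0\in H^1$ generates a unique maximal solution
$u\in C([0,T);H^1)$, with $T=T(u_0)\in(0,\infty]$; see Cazenave
\cite{Caz}. Solutions that are continuous in $H^1$ will be called
\textit{$H^1$ solutions}. They conserve the mass and the energy
$$
M[u]=\int|u|^2\,dx,\qquad
E[u]=\frac12\int|\nabla u|^2\,dx-\frac14\int|u|^4\,dx ,
$$
and we write $K(t)=\|\nabla u(t)\|_{L^2}^2$. The scaling
$u\mapsto\lambda u(\lambda x,\lambda^2t)$ preserves \eqref{E:NLS} and the
norms of $L^\infty_t\dot H^{1/2}_x$ and $L^8_tL^4_x$.

Let $Q$ be the ground state of $-Q+\Delta Q+Q^3=0$. The dynamics in the
region $M[u]E[u]<M[Q]E[Q]$ are now understood. Holmer-Roudenko
\cite{HR08} showed that a radial solution there scatters or blows up in
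finite time, according to whether $\|u_0\|_{L^2}\|\nabla u_0\|_{L^2}$ is
smaller or larger than its value at $Q$. Radial symmetry was removed from
the scattering statement by Duyckaerts-Holmer-Roudenko \cite{DHR}, and
recently from the blow-up statement by Yang \cite{Yang}. The threshold
level is treated in \cite{DR10}, and radial solutions slightly above it
in \cite{NS}.

At arbitrary energy one expects, as explained in \cite{HR08}, that a
solution either blows up or resolves into solitons and radiation. Much
less is proved. There are sufficient conditions for scattering and for
blow-up \cite{DR15}, an asymptotic description of bounded radial
solutions \cite{T04}, and bounds on the critical norm and the rate for
radial blow-up \cite{MR08,MRS}. We know of no result on the size of the
set where a general solution of \eqref{E:NLS} becomes singular, or on
what is left of the solution at that moment. For the Navier-Stokes
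equations the first question is answered by the theorem of
Caffarelli-Kohn-Nirenberg \cite{CKN}. Our aim is a corresponding theory
for \eqref{E:NLS}.

Since the Schr\"odinger flow does not smooth, we measure regularity in
the critical norms.

\begin{definition}\label{D:regular}
Let $u$ be defined for $0\le t<T$. A point $(x_0,t_0)$ with $0<t_0\le T$
is \emph{regular} if there are $\delta>0$ and $\zeta\in C_c^\infty(\R^3)$,
equal to $1$ near $x_0$, such that
$\zeta u\in L^8_tL^4_x\cap L^\infty_tH^{1/2}_x$ on the time interval
$(t_0-\delta,t_0+\delta)\cap(0,T)$. Otherwise it is \emph{singular}.
\end{definition}

We write $\cH^s$ for Hausdorff measure. Our main result is the following.

\begin{theorem}\label{T:main}
Let $u$ be an $H^1$ solution of \eqref{E:NLS} that blows up at time
$T<\infty$, and let $S$ be the set of $x$ for which $(x,T)$ is singular.
\begin{enumerate}
\item\label{I:crit} There is an absolute constant $\ep_*>0$ such that, at
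every $x\in S$,
$$
\limsup_{r\to0}\ \frac1r\int_{T-r^2}^T\int_{B_r(x)}|\nabla u|^2\ \ge\ \ep_* .
$$
\item\label{I:weak} If $\int_0^TK\,dt<\infty$, then
\begin{enumerate}
\item $S$ is nonempty and compact, and $\cH^1(S)=0$;
\item $u(t)$ converges strongly in $L^2(\R^3)$ as $t\to T$.
\end{enumerate}
\item\label{I:strong} If $\int_0^TK\,dt=\infty$, then all data in an $H^1$
neighborhood of $u_0$ blow up in finite time, and the blow-up time is
continuous at $u_0$.
\end{enumerate}
\end{theorem}

More can be said in terms of the blow-up rate. The next hypothesis is a
time average of the bound $\|\nabla u(t)\|_{L^2}\lesssim(T-t)^{-\beta}$.

\begin{theorem}\label{T:rate}
Let $u$, $T$, $S$ be as in Theorem \ref{T:main}, and suppose that
\begin{equation}\label{E:rate}
\int_t^T(T-s)K(s)\,ds\le A\,(T-t)^{2-2\beta}\qquad\text{for }0\le t<T .
\end{equation}
\begin{enumerate}
\item\label{I:slow} If $\frac14\le\beta<\frac12$, then $S$ has Hausdorff
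dimension at most $4\beta-1$. If $\beta=\frac14$, then $S$ has at most
$C(1+A)^3$ points.
\item\label{I:fast} If $\frac12\le\beta<\frac34$, then as $t\to T$ the
solution converges, weakly in $L^2$ and in measure, to some $u^*\in L^2$,
and
$$
|u(t)|^2\,dx\rightharpoonup|u^*|^2\,dx+\nu ,
$$
where the measure $\nu\ge0$ is concentrated on a set of Hausdorff
dimension at most $\beta/(1-\beta)$.
\end{enumerate}
\end{theorem}

These statements cover the three familiar regimes of collapse for
\eqref{E:NLS}. The self-similar rate is $\beta=\frac14$. It is the one
observed numerically \cite{SS}, and an exact self-similar solution (of
infinite mass) was constructed by Donninger-Sch\"orkhuber \cite{DS}.
Holmer-Roudenko \cite{HR11} and Zwiers \cite{Zw} constructed solutions
with $K(t)\sim\log|\log(T-t)|/(T-t)$ that concentrate mass on a circle.
For them $\int_0^TK$ barely diverges, and both $\cH^1(S)=0$ and the strong
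$L^2$ convergence fail. They also show that the bound $\beta/(1-\beta)$ is
attained in the limit $\beta\downarrow\frac12$. The contracting spheres of
\cite{HPR,MRS} have $\beta=\frac23$, and Merle-Rapha\"el-Szeftel
\cite{MRS} proved \eqref{E:rate} with this exponent for all radial
solutions. In the language of Zakharov-Kuznetsov \cite{ZK}, Theorem
\ref{T:main}\eqref{I:weak}(b) says that a collapse with
$\int_0^TK<\infty$ is \textit{weak}: no mass falls into the singularity.

The same method gives a dichotomy valid at all energies. For $z=(x,t)$ let
$P_r(z)=B_r(x)\times(t-r^2,t+r^2)$. Let $\cP^1$ be the one-dimensional
parabolic Hausdorff measure, defined by minimizing $\sum r_i$ over
coverings by small cylinders $P_{r_i}(z_i)$.

\begin{theorem}\label{T:global}
For every $u_0\in H^1$, at least one of the following holds.
\begin{enumerate}
\item\label{I:stable} All data in an $H^1$ neighborhood of $u_0$ blow up
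in finite time.
\item\label{I:leray} The $H^1$ solution with data $u_0$ extends to a
distributional solution
$u\in C([0,\infty);L^2)\cap L^2_{\mathrm{loc}}([0,\infty);H^1)$ of
constant mass such that
\begin{enumerate}
\item for each $b<\infty$, the singular points with $t\le b$ form a
compact set of finite $\cP^1$ measure;
\item the singular times form a closed set of locally finite $\cH^{1/2}$
measure, and $u$ is an $H^1$ solution on each complementary interval.
\end{enumerate}
\end{enumerate}
\end{theorem}

Scattering solutions are global, so \eqref{I:leray} holds for every $u_0$
on the boundary of the scattering set. These results stop short of the
expected picture in two ways. We do not prove that the singular set in
Theorem \ref{T:global} is empty, and we do not prove \eqref{E:rate} with
$\beta<\frac34$ for general nonradial solutions.

The argument of \cite{CKN} rests on the local energy inequality and on
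parabolic regularization. Neither is available for \eqref{E:NLS}: the
energy flux contains three derivatives, and waves can arrive from far away
at any speed. We use instead the dual of the local smoothing estimate,
which shows that $r^{-1}\iint_{B_r}|\nabla u|^2$ bounds the $\dot H^{1/2}$
norm of everything that enters $B_r$. Half a derivative was gained in this
way by Rapha\"el \cite{R06}, and in \cite{HR11,Zw}, for symmetric
solutions whose singular set is known in advance. For a general solution
the obstacle is the nonlinearity. If $\psi$ is a cutoff, the equation for
$\psi u$ contains $\psi|u|^2u$, which is controlled only by $u$ on a
larger ball. The estimate is scale invariant, so there is no gain with
which to iterate it.

The new step is to select, by the maximal theorem, a sphere such that each
shell just inside it carries an amount of $\iint|\nabla u|^2$ at most
proportional to its thickness. The smallness hypothesis then holds, at the
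appropriate scale, on \textit{every} Whitney ball of the interior. The
estimate on one Whitney ball involves only other Whitney balls. Together
these estimates form a closed system, which a continuity argument solves.

Several other ingredients are borrowed. The iteration and the covering
argument come from \cite{CKN}, and the use of a limiting measure from
Chen-Struwe \cite{ChSt}. Theorem \ref{T:main}\eqref{I:strong} and the a
priori bound behind Theorem \ref{T:global} are short consequences of
Yang's virial multiplier \cite{Yang}. Theorem \ref{T:global} parallels the
theory of borderline solutions of the supercritical heat equation
\cite{CDZ}, and Theorem \ref{T:rate}\eqref{I:fast} parallels the study of
the energy measure of fluids by Leslie-Shvydkoy \cite{LS}. For the
mass-critical NLS, Merle-Rapha\"el \cite{MR05} conjectured that mass
concentrates at finitely many points, and a proof has recently appeared
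\cite{Mass}; weak continuations in that case were studied by Tao
\cite{T09}. There the conserved mass is itself the critical quantity,
which is not so for \eqref{E:NLS}.

The paper is organized as follows. The linear estimates are collected in
\S\ref{S:local}, and the regularity criterion is proved in
\S\ref{S:criterion}. Two a priori bounds are derived in \S\ref{S:apriori}
and used in \S\ref{S:compactness} to pass to limits of solutions. In
\S\ref{S:dichotomy} we prove Theorems \ref{T:main},
\ref{T:rate}\eqref{I:slow} and \ref{T:global}, and in \S\ref{S:mass} we
prove Theorem \ref{T:rate}\eqref{I:fast}. Other powers and dimensions are
discussed in \S\ref{S:extensions}.

\section{Local theory and smoothing estimates}\label{S:local}

For a time interval $I$ and $\Omega\subset\R^3$, put
$$
\|v\|_{X(I,\Omega)}=\|v\|_{L^8(I;L^4(\Omega))},\qquad
\|v\|_{Y(I)}=\|v\|_{L^\infty(I;L^2)}+\|v\|_{L^{8/3}(I;L^4)} .
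$$
We omit $\Omega$ when it is $\R^3$. If $(i\partial_t+\Delta)v=F+f$ on $I$
and $s\in I$, the Strichartz estimates \cite{Caz} give
\begin{equation}\label{E:Str}
\|v\|_{Y(I)}\lesssim\|v(s)\|_{L^2}+\|F\|_{L^{8/5}_tL^{4/3}_x}
+\|f\|_{L^1_tL^2_x}.
\end{equation}
By H\"older's inequality,
\begin{equation}\label{E:Holder}
\||u|^2v\|_{L^{8/5}_tL^{4/3}_x}\le\|u\|_X^2\|v\|_Y,\qquad
\||u|^2v\|_{L^{8/3}_tL^{4/3}_x}\le\|u\|_X^2\|v\|_X .
\end{equation}
We also use the local smoothing estimates \cite{CS,Sj,Ve}: for any ball
$B_r$, any $\zeta\in C_c^\infty$ and any bounded interval $I$,
\begin{equation}\label{E:Kato}
\|e^{it\Delta}\phi\|_{L^2(\R\times B_r)}\lesssim r^{1/2}\|\phi\|_{\dot H^{-1/2}},
\qquad
\|\zeta e^{it\Delta}\phi\|_{L^2(I;H^{1/2})}\lesssim_{\zeta,|I|}\|\phi\|_{L^2}.
\end{equation}

\begin{lemma}[Localized sources]\label{L:linear}
Suppose $(i\partial_t+\Delta)v=F+f$ on $I=[s,b]$, where $f$ is supported
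in a fixed ball of radius $r$. Then
\begin{equation}\label{E:linX}
\|v\|_{X(I)}\lesssim\|v(s)\|_{\dot H^{1/2}}+\|F\|_{L^{8/3}_tL^{4/3}_x}
+r^{1/2}\|f\|_{L^2_tL^2_x}.
\end{equation}
If $r=1$ and $|I|\le32$, then also
\begin{equation}\label{E:linY}
\|v\|_{Y(I)}\lesssim\|v(s)\|_{L^2}+\|F\|_{L^{8/5}_tL^{4/3}_x}
+\|f\|_{L^2_tH^{-1/2}_x}.
\end{equation}
\end{lemma}

\begin{proof}
The Strichartz estimate in $L^8_tL^{12/5}_x$ and Sobolev embedding give
$\|e^{it\Delta}\phi\|_X\lesssim\|\phi\|_{\dot H^{1/2}}$. The contribution
of $F$ to \eqref{E:linX} is bounded by means of
$\|e^{it\Delta}\|_{L^{4/3}\to L^4}\lesssim|t|^{-3/4}$ and the
Hardy-Littlewood-Sobolev inequality. The dual of the first estimate in
\eqref{E:Kato} is
$$
\Big\|\int e^{-it\Delta}f(t)\,dt\Big\|_{\dot H^{1/2}}
\lesssim r^{1/2}\|f\|_{L^2_tL^2_x}.
$$
We compose it with the homogeneous bound and apply the Christ-Kiselev
lemma \cite{CK}, which is possible since $2<8$. This proves
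\eqref{E:linX}. The estimate \eqref{E:linY} follows in the same way from
\eqref{E:Str} and the second estimate in \eqref{E:Kato}, since
$2<\frac83$.
\end{proof}

Three standard facts from the local theory will be used. First, $H^1$
solutions depend continuously on the data on compact subintervals of their
lifespan, and Schwartz data give Schwartz solutions. Second, by
\eqref{E:Str} and \eqref{E:Holder} applied to $\nabla u$, an $H^1$ solution
can be continued as long as its $X$ norm is finite. Third, by
\eqref{E:linX} and \eqref{E:Holder}, distributional solutions are unique
in $C(I;L^2)\cap X(I)$.

Fix $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$,
and let $\chi_{x,r}=\chi((\cdot-x)/r)$. Multiplication by $\chi_{x,r}$ is
bounded on $L^2$ and, by the Sobolev inequality, on $\dot H^1$, uniformly
in $x$ and $r$. Interpolation yields
\begin{equation}\label{E:cut1}
\|\chi_{x,r}\phi\|_{\dot H^{1/2}}\lesssim\|\phi\|_{\dot H^{1/2}} .
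\end{equation}
We also have
\begin{equation}\label{E:cut2}
\|\chi_{x,r}\phi\|_{\dot H^{1/2}}^2
\le\|\chi_{x,r}\phi\|_{L^2}\|\nabla(\chi_{x,r}\phi)\|_{L^2}
\lesssim\int_{B_{2r}(x)}\big(r|\nabla\phi|^2+r^{-1}|\phi|^2\big).
\end{equation}
Finally, $H^1$ solutions of \eqref{E:NLS} and of the free equation satisfy
$\partial_t|u|^2=-2\nabla\cdot\I(\bar u\nabla u)$. Hence, for $\psi$ real,
bounded and Lipschitz,
\begin{equation}\label{E:transport}
\big|\,\|\psi u(t)\|_{L^2}-\|\psi u(s)\|_{L^2}\big|
\le2\int_s^t\big\||\nabla\psi|\,\nabla u(t')\big\|_{L^2}\,dt' .
\end{equation}

\section{The regularity criterion}\label{S:criterion}

All implicit constants in this section are absolute. In particular, they
do not depend on the solution outside the ball under consideration.

\begin{proposition}[Local small data theory]\label{P:local}
There is $\ep_0>0$ with the following property. Let $u$ be an $H^1$
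solution on $I=[t_0,t_1]$, let $|I|\le32r^2$, and suppose that
$$
\ep:=\|\chi_{x_0,2r}u(t_0)\|_{\dot H^{1/2}}^2
+\frac1r\int_I\int_{B_{2r}(x_0)}\big(|\nabla u|^2+r^{-2}|u|^2\big)\le\ep_0 .
$$
Then
$$
\|u\|_{X(I,B_r(x_0))}+\sup_{t\in I}\|\chi_{x_0,r/4}u(t)\|_{\dot H^{1/2}}
\lesssim\ep^{1/2}.
$$
\end{proposition}

\begin{proof}
By the symmetries of the equation, we may take $x_0=0$ and $r=1$.

\textit{Step 1. Choice of a sphere.} Let
$g(s)=\int_I\int_{|x|=s}|\nabla u|^2$ for $0<s<2$, and $g(s)=0$ otherwise.
Then $\|g\|_{L^1(\R)}\le\ep$. By the weak type inequality, there is
$R\in(\frac32,2)$ at which the Hardy-Littlewood maximal function of $g$ is
$\lesssim\ep$. Thus
\begin{equation}\label{E:shell}
\int_I\int_{R-s<|x|<R}|\nabla u|^2\lesssim\ep s\qquad\text{for all }s>0 .
\end{equation}
For $x\in B_R$ let $d(x)=R-|x|$ and $W(x)=B_{d(x)/8}(x)$. For $\tau\in I$
define
$$
Z(\tau)=\sup\big\{\|u\|_{X(J,W(x))}:\ x\in B_R,\ J\subset[t_0,\tau]
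\text{ an interval},\ |J|\le d(x)^2\big\}.
$$
We have $Z(t_0)=0$, and for $\tau<\tau'$,
$$
0\le Z(\tau')-Z(\tau)\le(\tau'-\tau)^{1/8}\|u\|_{L^\infty(I;L^4)} .
$$
So $Z$ is finite and continuous. Fix $\tau$ and write $Z=Z(\tau)$. Fix
also $x$ and $J=[a,b]$ as in the supremum, and set
$$
d=d(x),\qquad W^*=B_{d/4}(x),\qquad J^*=[a-d^2,b]\cap I,
$$
$$
\cA=\frac1d\int_{J^*}\int_{W^*}\big(|\nabla u|^2+d^{-2}|u|^2\big).
$$

\textit{Step 2. Smallness at the scale $d$.} We claim that for every
$L\ge2$,
\begin{equation}\label{E:A}
\cA\lesssim L^3\ep+L^{-3/2}Z^2 .
\end{equation}
If $d\ge1/L$, this follows from the definition of $\ep$. Otherwise, let
$x'$ be the point on the segment from $x$ to the origin with $d(x')=Ld$.
The convex set $\Omega=B_R\cap B_{2Ld}(x)$ contains $W^*$ and $W(x')$, and
$d(\cdot)<3Ld$ on $\Omega$. By \eqref{E:shell},
\begin{equation}\label{E:Omega}
\int_I\int_\Omega|\nabla u|^2\lesssim Ld\,\ep .
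\end{equation}
Let $c(t)$ be the average of $u(t)$ over $W(x')$. The radius of $W(x')$ is
comparable to the diameter of $\Omega$, so the Poincar\'e inequality on
convex sets gives
$\|u-c\|_{L^2(\Omega)}\lesssim Ld\|\nabla u\|_{L^2(\Omega)}$. With
\eqref{E:Omega}, this yields
$$
\cA\lesssim L^3\ep+\int_{J^*}|c(t)|^2\,dt .
$$
Now $|c(t)|\lesssim(Ld)^{-3/4}\|u(t)\|_{L^4(W(x'))}$ and
$|J^*|\le2d^2\le d(x')^2$. By H\"older's inequality in time,
$$
\int_{J^*}|c(t)|^2\,dt\lesssim(Ld)^{-3/2}(d^2)^{3/4}\|u\|_{X(J^*,W(x'))}^2
\le L^{-3/2}Z^2 ,
$$
which proves \eqref{E:A}.

\textit{Step 3. The $X$ bound.} Let $\psi=\chi_{x,d/8}$. It equals $1$ on
$W(x)$ and is supported in $W^*$. There is $s\in J^*$ with $s\le a$ and
$$
\|\psi u(s)\|_{\dot H^{1/2}}^2\lesssim\ep+\cA .
$$
Indeed, if $a-d^2<t_0$, we take $s=t_0$ and use $\psi=\psi\chi_{0,2}$ and
\eqref{E:cut1}. Otherwise we average \eqref{E:cut2} over $[a-d^2,a]$. On
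$[s,b]$ we have
$$
(i\partial_t+\Delta)(\psi u)=-\psi|u|^2u+f,\qquad
f=2\nabla\psi\cdot\nabla u+u\Delta\psi ,
$$
and $d\,\|f\|_{L^2_tL^2_x}^2\lesssim\cA$. Each $y\in W^*$ satisfies
$d(y)\ge\frac34d$. Therefore $W^*$ is covered by a bounded number of the
balls $W(y)$ with $y\in W^*$, and $J^*$ by four subintervals of length at
most $d^2/2\le d(y)^2$. It follows that $\|u\|_{X(J^*,W^*)}\lesssim Z$. By
\eqref{E:linX}, \eqref{E:Holder} and \eqref{E:A},
$$
\|u\|_{X(J,W(x))}\le C\big(L^{3/2}\ep^{1/2}+L^{-3/4}Z+Z^3\big).
$$
Take the supremum over $x$ and $J$, and fix $L$ with
$CL^{-3/4}\le\frac12$. We obtain $Z(\tau)\le C'(\ep^{1/2}+Z(\tau)^3)$ for
all $\tau\in I$. If $\ep_0$ is small, continuity gives
$Z(t_1)\lesssim\ep^{1/2}$. Since $d(\cdot)\ge\frac12$ on $B_1$ and
$|I|\le32$, we conclude that $\|u\|_{X(I,B_1)}\lesssim\ep^{1/2}$.

\textit{Step 4. The $H^{1/2}$ bound.} Now let $\psi=\chi_{0,1/4}$ and
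$v=\psi u$, and define $f$ as above, so that
$\|f\|_{L^2_tL^2_x}\lesssim\ep^{1/2}$. By \eqref{E:cut1}, Sobolev
embedding and \eqref{E:transport},
$$
\|v(t_0)\|_{\dot H^{1/2}}+\|v\|_{L^\infty(I;L^2)}\lesssim\ep^{1/2}.
$$
For $|h|\le\frac14$ put $\delta_hv=v(\cdot+h)-v$ and
$U=(|u|+|u(\cdot+h)|)\mathbf 1_{B_{3/4}}$. By Step 3,
$\|U\|_{X(I)}\lesssim\ep^{1/2}$. From
$\psi\,\delta_hu=\delta_hv-(\delta_h\psi)u(\cdot+h)$ we get the pointwise
bound
$$
|\delta_h(\psi|u|^2u)|\lesssim U^2|\delta_hv|+|h|U^3 .
$$
Apply \eqref{E:linY} to $\delta_hv$. The term
$\|U\|_X^2\|\delta_hv\|_Y$ can be absorbed on the left, which leaves
$$
\|\delta_hv\|_{Y(I)}\lesssim\|\delta_hv(t_0)\|_{L^2}
+\|\delta_hf\|_{L^2_tH^{-1/2}_x}+|h|\ep^{3/2}.
$$
Square this and integrate against $|h|^{-4}dh$ over $|h|\le\frac14$. Since
$\int_{\R^3}|e^{ih\cdot\xi}-1|^2|h|^{-4}dh$ is a constant multiple of
$|\xi|$, the right side contributes $\lesssim\ep$. The left side, together
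with $\|v\|_{L^\infty L^2}^2$, controls $\sup_I\|v(t)\|_{\dot H^{1/2}}^2$.
\end{proof}

From now on, integrals over $P_r(z)$ are taken only over times in $(0,T)$.
Set
$$
\cE[u](z,r)=\frac1r\iint_{P_r(z)}\big(|\nabla u|^2+r^{-2}|u|^2\big).
$$

\begin{corollary}[One-scale criterion]\label{C:onescale}
There is $\ep_1>0$ with the following property. Let $u$ be an $H^1$
solution on $[0,T)$, and let $z=(x,t)$ with $r^2<t\le T$. If
$\cE[u](z,r)\le\ep_1$, then on $I=(t-r^2/2,t+r^2)\cap(0,T)$,
$$
\|u\|_{X(I,B_{r/4}(x))}+\sup_{s\in I}\|\chi_{x,r/16}u(s)\|_{\dot H^{1/2}}
\lesssim\cE[u](z,r)^{1/2}.
$$
\end{corollary}

\begin{proof}
Averaging \eqref{E:cut2}, we find $t_0\in(t-r^2,t-r^2/2)$ with
$\|\chi_{x,r/2}u(t_0)\|_{\dot H^{1/2}}^2\lesssim\cE[u](z,r)$. Apply
Proposition \ref{P:local}, with radius $r/4$, on $[t_0,t_1]$ for each
$t_1\in I$.
\end{proof}

We next remove the term $|u|^2$ from the criterion. We say that $z$ is
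\textit{uniformly regular} for a sequence $u_n$ if, for one choice of
$\zeta$ and $\delta$, the norms in Definition \ref{D:regular} stay bounded
as $n\to\infty$.

\begin{proposition}[Gradient criterion]\label{P:gradient}
There is $\ep_*>0$ with the following property. Let $u_n$ be $H^1$
solutions on $[0,T)$ with bounded mass, and let $z=(x,t)$ with
$0<t\le T$. Put
$$
k(r)=\limsup_{n\to\infty}\frac1r\iint_{P_r(z)}|\nabla u_n|^2 .
$$
If $\limsup_{r\to0}k(r)<\ep_*$, then $z$ is uniformly regular.
\end{proposition}

\begin{proof}
Let
$$
m(r)=\limsup_{n\to\infty}\ \sup_{|s-t|<r^2,\ s<T}\
\frac1r\int_{B_r(x)}|u_n(s)|^2 ,
$$
which is finite. Let $0<\theta\le\frac12$, and write
$\kappa_n=\iint_{P_r(z)}|\nabla u_n|^2$. Choose $s'\in(t-r^2,t-r^2/2)$
with $r^2\|\nabla u_n(s')\|_{L^2(B_r(x))}^2\le2\kappa_n$. The Poincar\'e
inequality on $B_r(x)$ gives
$$
\|u_n(s')\|_{L^2(B_{2\theta r}(x))}
\lesssim\theta^{3/2}\|u_n(s')\|_{L^2(B_r(x))}+\kappa_n^{1/2}.
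$$
By \eqref{E:transport} with $\psi=\chi_{x,\theta r}$, for $|s-t|<r^2$ and
$s<T$,
$$
\|u_n(s)\|_{L^2(B_{\theta r}(x))}
\le\|u_n(s')\|_{L^2(B_{2\theta r}(x))}+C\theta^{-1}\kappa_n^{1/2}.
$$
Hence $m(\theta r)\le C\theta^2m(r)+C\theta^{-3}k(r)$. Fix $\theta$ with
$C\theta^2\le\frac12$ and iterate. We find arbitrarily small $r$ with
$k(r)+m(r)\lesssim\ep_*$. Since
$\limsup_n\cE[u_n](z,r)\le k(r)+2m(r)$, Corollary \ref{C:onescale} applies
to $u_n$ for all large $n$, provided $\ep_*$ is small.
\end{proof}

\section{A priori bounds}\label{S:apriori}

Single out one coordinate $y=x_k$, denote the other two by $x'$, and let
$$
m(y,t)=\int|u|^2\,dx',\qquad p(y,t)=\I\int\bar u\,\partial_yu\,dx' .
$$
We quote the following from Yang \cite[Lemmas 2.3 and 3.1]{Yang}. It
involves no assumption on $M[u]E[u]$.

\begin{lemma}[Virial multiplier]\label{L:Yang}
Let $u\ne0$ be a Schwartz solution of \eqref{E:NLS}, and let
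$0<\theta_0<\theta_1$ with $L=\log(\theta_1/\theta_0)>1$. There is a
function $G(y,t)$, which is a locally Lipschitz curve in
$G(\cdot,0)+L^2(\R)$, such that $0\le G\le M[u]/\theta_0$ and the
following hold. The slope $h=\partial_yG$ is Lipschitz in $y$, satisfies
$0\le h\le1$, and equals $1$ where $m\ge\theta_1$. Moreover,
$$
\Big|\int\partial_yh\,\partial_ym\,dy\Big|\le\frac CL\|\partial_yu\|_{L^2}^2,
\qquad \int p\,\partial_tG\,dy\le0\quad\text{for a.e. }t .
$$
\end{lemma}

\begin{proposition}[Gradient bound before blow-up]\label{P:virial}
Let $u$ be an $H^1$ solution on $[0,b+\tau]$, where $\tau>0$. Write
$M=M[u]$ and $E_+=\max(E[u],0)$. Then
$$
\int_0^bK\,dt\le12E_+b+C\big(M^3\tau^{-1}+M^{3/2}K(0)^{1/2}\big).
$$
\end{proposition}

\begin{proof}
By continuous dependence, we may assume that $u\neq0$ is a Schwartz
solution. The momentum equation integrated in $x'$ reads
$$
\partial_tp=-\partial_y\Big(\int\big(2|\partial_yu|^2-\tfrac12|u|^4\big)dx'
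-\tfrac12\partial_y^2m\Big).
$$
Thus $J_k=\int Gp\,dy$ satisfies, for a.e. $t$,
$$
J_k'\le\int h\big(2|\partial_yu|^2-\tfrac12|u|^4\big)dx
+\frac12\int\partial_yh\,\partial_ym\,dy .
$$
The 2d Gagliardo-Nirenberg inequality gives
$\int|u|^4dx'\lesssim m\int|\nabla_{x'}u|^2dx'$, and so
$\int(1-h)|u|^4dx\lesssim\theta_1K$. Let $\Phi=-(J_1+J_2+J_3)$, and note
that $2K-\frac32\|u\|_{L^4}^4=6E[u]-K$. Fixing $\theta_1$ small and then
$L$ large, we obtain
$$
\Phi'\ge\tfrac12K-6E_+,\qquad \Phi^2\le C_0M^3K ,
$$
with $C_0$ absolute. Suppose that $\Phi(b)>(24C_0M^3E_+)^{1/2}$. Then
$\Phi'\ge\Phi^2/(4C_0M^3)$ on $[b,b+\tau]$, which forces
$\Phi(b)\le4C_0M^3/\tau$. In either case
$\Phi(b)\lesssim M^3\tau^{-1}+M^{3/2}K(0)^{1/2}$, because $E_+\le K(0)$.
Integrating the inequality for $\Phi'$ over $[0,b]$ finishes the proof.
\end{proof}

The second bound uses a convex truncation of the density, in the manner of
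DiPerna-Lions \cite{DL}.

\begin{lemma}[No concentration of mass]\label{L:equi}
Let $u$ be an $H^1$ solution on $[0,t]$. For every measurable
$\Omega\subset\R^3$ and all $\lambda,L>0$,
$$
\int_\Omega|u(t)|^2\le\lambda e^L|\Omega|+\frac1\lambda\|u(0)\|_{L^4}^4
+\frac2L\int_0^tK\,ds .
$$
\end{lemma}

\begin{proof}
Again we may assume that $u$ is a Schwartz solution. Define $\Psi$ by
$\Psi(0)=0$ and $\Psi'(\rho)=\min\{1,L^{-1}\log_+(\rho/\lambda)\}$. Then
$\rho-\lambda e^L\le\Psi(\rho)\le\rho^2/\lambda$, $\Psi\ge0$, and
$0\le\rho\Psi''\le1/L$. With $\rho=|u|^2$,
$$
\frac d{dt}\int\Psi(\rho)=2\int\Psi''(\rho)\,\nabla\rho\cdot\I(\bar u\nabla u)
\le2\int\Psi''(\rho)\,\rho|\nabla u|^2\le\frac2LK .
$$
The claim follows on integrating in time.
\end{proof}

\section{Compactness}\label{S:compactness}

The next proposition will be applied both to a sequence of global
solutions and to the constant sequence formed by one blow-up solution.

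\begin{proposition}[Limits of solutions]\label{P:limit}
Let $0<T\le\infty$, and let $u_n$ be $H^1$ solutions on $[0,T)$ such that
$u_n(0)$ converges in $H^1$ and
$\sup_n\int_0^b\|\nabla u_n\|_{L^2}^2\,dt<\infty$ for every finite
$b\le T$. Along a subsequence, $|\nabla u_n|^2\mathbf 1_{0<t<T}\,dx\,dt$
converges weakly to a measure $\sigma$, and the following hold for every
finite $b\le T$.
\begin{enumerate}
\item\label{I:conv} $u_n$ converges in $L^2$, uniformly on $[0,b)$, to a
distributional solution $u\in C([0,b];L^2)\cap L^2((0,b);H^1)$.
\item\label{I:cover} The points with $0<t\le b$ that are not uniformly
regular form a compact set $\Sigma_b$, which contains the singular points
of $u$ with $t\le b$. For every $\delta>0$ there are disjoint closed
cylinders $\overline{P_{r_i}(z_i)}$ with $z_i\in\Sigma_b$ and $r_i<\delta$
such that
\begin{equation}\label{E:cover}
\Sigma_b\subset\bigcup_i\overline{P_{5r_i}(z_i)},\qquad
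\sigma\big(\overline{P_{r_i}(z_i)}\big)\ge\tfrac12\ep_*r_i .
\end{equation}
In particular, $\cP^1(\Sigma_b)<\infty$.
\item\label{I:ext} If $0<t\le b$ and $u$ has no singular point at time
$t$, then $u\in X(I)$, where $I=(t-\delta,t+\delta)\cap(0,T)$ for some
$\delta>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Step 1. Weak limits.} The masses are bounded, so the equation and
the Gagliardo-Nirenberg inequality give
$$
\|\partial_tu_n\|_{H^{-2}}\lesssim1+\|u_n\|_{L^3}^3
\lesssim1+\|\nabla u_n\|_{L^2}^{3/2}.
$$
Hence the $u_n$ are uniformly H\"older continuous from $[0,b)$ to
$H^{-2}$. Along a subsequence there is a weakly continuous
$u:[0,b]\to L^2$, for all $b$, such that
\begin{equation}\label{E:weak}
u_n(t_n)\rightharpoonup u(t)\quad\text{in }L^2\qquad
\text{whenever }t_n<T,\ t_n\to t\le b .
\end{equation}
We may also assume that $\sigma$ exists. It is finite on bounded time
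intervals. The bound in $L^2_tH^1_x$ and Rellich's theorem give
$u_n\to u$ in $L^2_t(L^2_x)_{\mathrm{loc}}$. The $u_n$ are also bounded in
$L^{10/3}_{t,x}$, so $|u_n|^2u_n\to|u|^2u$ in $L^1_{\mathrm{loc}}$, and $u$
is a distributional solution. By lower semicontinuity of the norms, a
uniformly regular point is regular for $u$.

\textit{Step 2. Spatial infinity.} Fix $0<t\le b$ and $r<\sqrt t$. For
$x\in\frac r{32}\mathbb Z^3$ put
$$
\ep_x=r^{-1}\sigma\big(\overline{P_r(x,t)}\big)+r^{-3}\iint_{P_r(x,t)}|u|^2 .
$$
Then $\sum_x\ep_x<\infty$ and $\limsup_n\cE[u_n]((x,t),r)\le\ep_x$. Thus
Corollary \ref{C:onescale} applies for all but finitely many $x$. Let
$I=(t-r^2/2,t+r^2)\cap(0,T)$. We obtain $R$ such that every point with
$|x|>R$ and time in $I\cup\{t\}$ is uniformly regular, and
$$
\|u\|_{X(I,\{|x|>R\})}^4\le\sum_{\ep_x<\ep_1}\|u\|_{X(I,B_{r/4}(x))}^4
\lesssim\sum_x\ep_x^2<\infty .
$$
Covering $\overline{B_R}$ by finitely many neighborhoods as in Definition
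\ref{D:regular} now gives \eqref{I:ext}.

\textit{Step 3. The covering.} Uniform regularity is an open condition. It
holds for all small $t$ by the local theory. With Step 2, this shows that
$\Sigma_b$ is compact. By Proposition \ref{P:gradient}, each
$z\in\Sigma_b$ has arbitrarily small $r$ with
$\sigma(\overline{P_r(z)})\ge\frac12\ep_*r$. The cylinders are the balls of
the metric $\max(|x-x'|,|t-t'|^{1/2})$, so the Vitali covering lemma gives
\eqref{E:cover}. For $\delta\le1$ it follows that
$\sum r_i\le2\ep_*^{-1}\sigma(\{t\le b+1\})$. This proves
\eqref{I:cover}.

\textit{Step 4. Strong convergence.} Let $t_n\to t$ as in \eqref{E:weak}.
The slice $N=\{x:(x,t)\in\Sigma_b\}$ is compact and has finite $\cH^1$
measure, so it is a Lebesgue null set. The sequence $u_n(t_n)$ is bounded
in $H^{1/2}_{\mathrm{loc}}(\R^3\setminus N)$. It therefore converges to
$u(t)$ in $L^2$ on each compact subset of $\R^3\setminus N$. By Lemma
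\ref{L:equi}, with $\lambda$ and $L$ large, its mass on a small
neighborhood of $N$ is uniformly small. By \eqref{E:transport} with
$\psi=1-\chi_{0,R}$, so is its mass outside a large ball. Hence the
convergence in \eqref{E:weak} is strong. Since $t_n\to t$ was arbitrary,
$u$ is continuous in $L^2$ and the convergence is uniform. This proves
\eqref{I:conv}.
\end{proof}

\section{Weak collapse versus stable blow-up}\label{S:dichotomy}

\begin{proof}[Proof of Theorem \ref{T:main}]
Part \eqref{I:crit} is Proposition \ref{P:gradient} for the constant
sequence $u_n=u$.

For part \eqref{I:weak}, apply Proposition \ref{P:limit} to the same
sequence with $b=T$. Then $\sigma=|\nabla u|^2\mathbf 1_{0<t<T}\,dx\,dt$
and $\Sigma_T=S\times\{T\}$. So $S$ is compact and $u(t)$ converges in
$L^2$. The cylinders in \eqref{E:cover} are centered at time $T$, whence
$$
\sum_ir_i\le\frac2{\ep_*}\int_{T-\delta^2}^TK\,dt\longrightarrow0
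\qquad\text{as }\delta\to0 .
$$
Thus $\cH^1(S)=0$. If $S$ were empty, Proposition
\ref{P:limit}\eqref{I:ext} would give $u\in X((T-\delta,T))$, and $u$
could be continued past $T$.

For part \eqref{I:strong}, let $u_{0,n}\to u_0$ in $H^1$, and suppose that
$T(u_{0,n})>T+\tau$ for all $n$ and some $\tau>0$. Proposition
\ref{P:virial} bounds $\int_0^T\|\nabla u_n\|_{L^2}^2\,dt$ uniformly in
$n$. By continuous dependence, $\int_0^TK<\infty$, a contradiction. So the
blow-up time is upper semicontinuous at $u_0$. It is always lower
semicontinuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:rate}\eqref{I:slow}]
Summing \eqref{E:rate} over dyadic intervals gives
$$
\int_{T-r^2}^TK\,dt\lesssim_\beta Ar^{2-4\beta}.
$$
In particular $\int_0^TK<\infty$, and we can use the covering
\eqref{E:cover} as above. The number of $i$ with $r/2<r_i\le r$ is
$\lesssim_\beta Ar^{1-4\beta}$. For $s>4\beta-1$ it follows that
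$\sum r_i^s\to0$ as $\delta\to0$, so that $\cH^s(S)=0$.

Now let $\beta=\frac14$. Take $n$ distinct points of $S$, and take $r$ so
small that the balls of radius $r$ around them are disjoint. Call their
union $\Omega$. By Corollary \ref{C:onescale} and the H\"older and Sobolev
inequalities,
$$
n\ep_1\le\frac1r\int_{T-r^2}^T\Big(K+r^{-2}|\Omega|^{2/3}\|u\|_{L^6}^2\Big)dt
\lesssim A(1+n^{2/3}).
$$
Hence $n\lesssim(1+A)^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:global}]
If \eqref{I:stable} fails, there are forward global $H^1$ solutions $u_n$
with $u_n(0)\to u_0$ in $H^1$. By Proposition \ref{P:virial}, they satisfy
the hypotheses of Proposition \ref{P:limit} with $T=\infty$. The limit $u$
has constant mass. By continuous dependence, it equals the $H^1$ solution
on $[0,T(u_0))$. Its singular points with $t\le b$ form a closed subset of
$\Sigma_b$, which proves (a).

A cylinder of radius $r$ projects onto a time interval of length $2r^2$.
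So the set of singular times is closed and has locally finite $\cH^{1/2}$
measure. Let $J$ be a complementary open interval. By Proposition
\ref{P:limit}\eqref{I:ext}, $u\in X(I)$ for every compact interval
$I\subset J$. Choose $s\in J$ with $u(s)\in H^1$. By uniqueness in $X$, the
function $u$ agrees with the $H^1$ solution issuing from $u(s)$, in both
time directions. By the continuation criterion, that solution exists on
all of $J$. This proves (b).
\end{proof}

\section{Loss of mass at faster rates}\label{S:mass}

We now prove Theorem \ref{T:rate}\eqref{I:fast}. The idea is that on each
dyadic time interval the solution is nearly free outside a controlled
number of balls, whose radius exceeds the distance that the bulk of the
mass can still travel.

Let $D=\beta/(1-\beta)$, so that $1\le D<3$, and fix $\eta>0$ with
$D+\eta<3(1-\eta)$. Constants may depend on $A$, $\beta$, $\eta$ and
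$M[u]$. For large $j$ put
$$
\tau_j=2^{-j},\qquad d_j=\tau_j^{1-\beta},\qquad \ell_j=d_j^{1-\eta}.
$$
Then $\tau_j\le d_j^2\le\ell_j^2$ and $d_j/\tau_j=d_j^{-D}$. By
\eqref{E:rate}, there are $t_j\in(T-\tau_j,T-\tau_j/2)$ such that, with
$I_j=[t_j,t_{j+1}]$,
\begin{equation}\label{E:dyadic}
\tau_j^2K(t_j)+\tau_j\int_{I_j}K\,dt\lesssim d_j^2 .
\end{equation}
In particular $\int_{t_j}^TK^{1/2}dt\lesssim d_j$. By \eqref{E:transport},
the measures $|u(t)|^2dx$ are tight and converge weakly to a measure $\mu$
as $t\to T$. Moreover, for real, bounded, Lipschitz $\psi$,
\begin{equation}\label{E:mu}
\big|\,\|\psi u(t)\|_{L^2}-\|\psi\|_{L^2(\mu)}\big|
\lesssim d_j\|\nabla\psi\|_{L^\infty}\qquad\text{for }t\ge t_j .
\end{equation}

\begin{lemma}[Free evolution off an exceptional set]\label{L:free}
Let $w_j(t)=u(t)-e^{i(t-t_j)\Delta}u(t_j)$. For large $j$ there is a union
$Z_j$ of at most $Cd_j^{-D-\eta}$ balls of radius $\ell_j$ such that
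$$
\sup_{t\in I_j}\|w_j(t)\|_{L^2(\R^3\setminus Z_j)}\lesssim d_j^\eta .
$$
\end{lemma}

\begin{proof}
We drop the index $j$ from $\tau$, $d$, $\ell$, $I$ and $w$. Cover $\R^3$
by balls $B$ of radius $\ell$ whose dilates $8B$ have bounded overlap. Let
$\ep_B$ be the quantity $\ep$ of Proposition \ref{P:local} for the ball
$2B$ and the interval $I$. By the first inequality in \eqref{E:cut2}, the
Cauchy-Schwarz inequality and \eqref{E:dyadic},
$$
\sum_B\ep_B\lesssim K(t_j)^{1/2}+\ell^{-1}+\ell^{-1}\int_IK\,dt+\ell^{-3}\tau
\lesssim d^{-D}.
$$
Let $Z_j$ be the union of the balls with $\ep_B>d^\eta$. There are
$\lesssim d^{-D-\eta}$ of them. On each remaining ball, Proposition
\ref{P:local} gives $\|u\|_{X(I,2B)}^2\lesssim d^\eta$.

For such a ball, with center $x$, let $\psi_B=\chi_{x,\ell}$. Applying
\eqref{E:Str} and \eqref{E:Holder} to $\psi_Bu$, and absorbing the
nonlinear term, we get
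$$
\|\psi_Bu\|_{Y(I)}\lesssim\|\psi_Bu(t_j)\|_{L^2}
+\|[\Delta,\psi_B]u\|_{L^1_tL^2_x}.
$$
Next, $(i\partial_t+\Delta)(\psi_Bw)=-|u|^2\psi_Bu+[\Delta,\psi_B]w$ and
$w(t_j)=0$, so
$$
\|\psi_Bw\|_{Y(I)}\lesssim d^\eta\|\psi_Bu\|_{Y(I)}
+\|[\Delta,\psi_B]w\|_{L^1_tL^2_x}.
$$
Square and sum over these balls, which cover $\R^3\setminus Z_j$. Using
Cauchy-Schwarz in time and \eqref{E:dyadic},
$$
\sup_{t\in I}\|w(t)\|_{L^2(\R^3\setminus Z_j)}^2
\lesssim d^{2\eta}+\tau\int_I\Big(\frac{K(t)+K(t_j)}{\ell^2}+\frac1{\ell^4}\Big)dt
\lesssim d^{2\eta}. \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:rate}\eqref{I:fast}]
Let $Z_j'$ and $Z_j''$ be the closed neighborhoods of $Z_j$ of widths
$\ell_j$ and $2\ell_j$. Put
$$
V_{J,j}=\bigcup_{J\le k\le j}Z_k',\qquad V_J=\bigcup_{k\ge J}Z_k',\qquad
V_J^*=\bigcup_{k\ge J}Z_k'' .
$$
By the choice of $\eta$, we have $|V_J|\to0$ as $J\to\infty$.

\textit{Step 1. The profile.} For $t\in I_j$ and $j\ge J$,
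$$
u(t)-e^{i(t-t_J)\Delta}u(t_J)
=w_j(t)+\sum_{J\le k<j}e^{i(t-t_{k+1})\Delta}w_k(t_{k+1}).
$$
By \eqref{E:dyadic}, $\tau_k\|\nabla w_k(t_{k+1})\|_{L^2}\lesssim d_k$. Use
Lemma \ref{L:free}, and then \eqref{E:transport} for the free equation
with $\psi=\min\{1,\operatorname{dist}(\cdot,Z_k)/\ell_k\}$. This shows
that the $k$th term of the sum has norm
$\lesssim d_k^\eta+d_k/\ell_k\lesssim d_k^\eta$ in
$L^2(\R^3\setminus Z_k')$. Therefore
\begin{equation}\label{E:almostfree}
\|u(t)-e^{i(t-t_J)\Delta}u(t_J)\|_{L^2(\R^3\setminus V_{J,j})}
\lesssim d_J^\eta .
\end{equation}
As $t\to T$, the free solution in \eqref{E:almostfree} converges in $L^2$
to a function $f_J$. The sets $V_J$ decrease with $J$, so $u(t)$ is Cauchy
in $L^2(\R^3\setminus V_J)$ for every $J$. Hence $u(t)$ converges in
measure to a function $u^*$. Being bounded in $L^2$, it also converges
weakly, and
\begin{equation}\label{E:ustar}
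\|u^*-f_J\|_{L^2(\R^3\setminus V_J)}\lesssim d_J^\eta .
\end{equation}
By weak convergence, $|u(t)-u^*|^2dx$ converges to $\nu:=\mu-|u^*|^2dx$,
so $\nu\ge0$.

\textit{Step 2. The defect.} Let $g$ be Lipschitz with $0\le g\le1$. We
keep $J$ fixed and let $t\to T$, with $t\in I_j$. Since $V_{J,j}$
increases to $V_J$, \eqref{E:almostfree} and \eqref{E:ustar} give
$$
\limsup_{t\to T}\|gu(t)\|_{L^2(\R^3\setminus V_{J,j})}
\le\|gu^*\|_{L^2}+Cd_J^\eta .
$$
The function $\psi_j=(1-\operatorname{dist}(\cdot,V_{J,j})/\ell_j)_+$
equals $1$ on $V_{J,j}$ and vanishes outside $V_J^*$. Apply \eqref{E:mu}
to $g\psi_j$. Since $d_j/\ell_j\to0$, we get
$$
\limsup_{t\to T}\int_{V_{J,j}}g^2|u(t)|^2\,dx\le\int_{V_J^*}g^2\,d\mu .
$$
Combine the two bounds and let $J\to\infty$. With $Z=\bigcap_JV_J^*$, the
result is $\int g^2d\nu\le\int_Zg^2d\mu$. So $\nu$ is concentrated on $Z$.

For every $J$, the set $Z$ is covered by the sets $Z_k''$ with $k\ge J$.
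Each of these is a union of $\lesssim d_k^{-D-\eta}$ closed balls of
radius $3d_k^{1-\eta}$. Thus $Z$ has dimension at most
$(D+\eta)/(1-\eta)$. The measure $\nu$ does not depend on $\eta$.
Intersecting the sets $Z$ along a sequence $\eta\to0$ completes the proof.
\end{proof}

\section{Extensions to other powers and dimensions}\label{S:extensions}

The arguments of \S\ref{S:criterion} and \S\ref{S:mass} do not use the
sign of the nonlinearity or the conservation of energy. They depend on the
fact that the half derivative gained by local smoothing reaches the
critical regularity. For $i\partial_tu+\Delta u+|u|^{p-1}u=0$ on $\R^N$,
with $s_c=\frac N2-\frac2{p-1}$, this is so when $0<s_c\le\frac12$. For
$N\ge2$, the multiplier of Lemma \ref{L:Yang} has been extended to that
range by Liu-Yang \cite{LY}. We therefore expect Theorems \ref{T:main} and
\ref{T:global} to hold there, with $r^{-2s_c}\iint|\nabla u|^2$ as the
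scale-invariant quantity and $2s_c$ as the dimension. We have not carried
this out. For $s_c>\frac12$, the quantity $\iint|\nabla u|^2$ no longer
controls the critical norm of incoming waves, and a different criterion is
needed.

Two questions remain for \eqref{E:NLS} itself. The first is whether the
weak solutions of Theorem \ref{T:global} can have singular points at all.
If they cannot, then the set of data that blow up is open, and every datum
on the boundary of the scattering set is global. The second is whether the
radial bound \eqref{E:rate} with $\beta=\frac23$ holds without symmetry.
If it does, then by Theorem \ref{T:rate} every blow-up solution has a
limiting profile and loses mass only on a set of dimension at most two.

\end{document}
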